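\documentclass[a4paper,11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{component}[theorem]{Component}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defeq}{\coloneqq}
\newcommand{\Dia}{\Diamond}
\newcommand{\Past}{\Diamond^{-}}
\newcommand{\near}[1]{\langle #1 \rangle}
\newcommand{\Kt}{\mathbf{K}_t}
\newcommand{\logic}[1]{\mathbf{#1}}
\newcommand{\cls}[1]{\mathcal{#1}}
\newcommand{\Tense}{\mathsf{Tense}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\RSym}{\mathsf{RSym}}
\newcommand{\Split}{\mathsf{split}}
\newcommand{\Tw}{\mathrm{Tw}}
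\newcommand{\T}{\mathrm{T}}
\newcommand{\rev}{\mathord{\sim}}

\title{Undecidability of unification in modal logics with converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  A formula is unifiable in a logic when one of its substitution instances is a theorem.
  Unifiability is decidable for intuitionistic logic and for the modal logics $\logic{K4}$ and $\logic{S4}$, and it is known to become undecidable in the presence of a universal modality or of nominals.
  We show that a converse modality is already enough.
  Unifiability, and with it the admissibility of rules, is undecidable in the minimal tense logic and in its transitive extension.
  So is unifiability in the description logic $\mathcal{ALCI}$.
  If formulas may contain a single parameter, unifiability is also undecidable in $\logic{KB}$, in $\logic{KTB}$, in multi-agent epistemic logic, and in bi-intuitionistic logic.

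  The proof has two parts.
  A symmetry-breaking argument glues finitely many substitutions, each of which works at some points of a Kripke model, into one that works at all points.
  A twist construction, which pairs a frame with its dual, then trades a relation and its converse for one symmetric relation while preserving and reflecting unifiability.
\end{abstract}

\section{Introduction}

The \emph{unification problem} for a propositional logic $L$ asks whether a given formula $\psi$ has a substitution instance $\sigma\psi$ that is a theorem of $L$.
In algebraic terms, it asks whether an equation has a solution in a free algebra.
One often allows $\psi$ to contain \emph{parameters}, atoms that the substitution must leave fixed, which serve as the coefficients of the equation.
The problem is a special case of recognizing \emph{admissible rules}: in a consistent logic, the rule $\psi/\bot$ is admissible exactly when $\psi$ has no unifier.
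It also arises in description logic, where Baader and Narendran \cite{baader-narendran} proposed it as a way to detect redundant concepts.
Baader and Ghilardi \cite{baader-ghilardi} survey both traditions.

The problem is well understood for the standard logics of transitive frames.
Rybakov \cite{rybakov:92,rybakov:97} proved admissibility decidable for intuitionistic logic and for $\logic{K4}$, $\logic{S4}$, and many of their relatives.
Ghilardi \cite{ghilardi:99,ghilardi:00} described the unifiers in these logics by means of projective formulas, and Je\v{r}\'abek \cite{jerabek} extended that theory to rules with parameters.
In the other direction, Wolter and Zakharyaschev \cite{wolter-zakharyaschev} showed that unifiability is undecidable for $\logic{K}$ and $\logic{K4}$ with a universal modality, and for basic hybrid logics.
They deduced undecidability for description logics with inverse roles such as $\mathcal{SHI}$, relative to a role box, where transitive roles and role hierarchies supply the universal modality.

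Between these two groups lie the logics in which the accessibility relation can be followed backwards, but in which no formula sees a whole connected component.
They include the minimal tense logic $\Kt$, its notational variant $\mathcal{ALCI}$, the symmetric logics $\logic{KB}$ and $\logic{KTB}$, the epistemic logics $\logic{S5}_n$ for $n \geq 2$, and bi-intuitionistic logic.
Wolter and Zakharyaschev's unifiers branch on a condition that has one truth value throughout the relevant part of a model, and these logics offer no such condition.
Balbiani and Gencer \cite{balbiani-gencer} showed that unification with parameters in the logics between $\logic{KB}$ and $\logic{KTB}$ is nullary, meaning that minimal complete sets of unifiers need not exist, but this does not determine whether unifiability can be decided.
As far as we know, decidability has remained open for $\Kt$ and, in the presence of parameters, for each of the other logics just listed.

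\subsection{Contributions}

We prove that all of these problems are undecidable, already for formulas in two variables.

We move between directed and symmetric frames by a \emph{twist construction}.
Cavallo and Sattler \cite{cavallo-sattler} use a construction of this kind to show that a reversal on the interval is a conservative addition to certain cubical type theories; the name comes from Kracht \cite{kracht:98}.
Their observation is that a structure with no involution acquires one when it is placed beside its dual, since the two factors can be exchanged.
The dual of a frame $(W,R)$ is $(W,R^{-1})$.
On the disjoint union of the two, a step along the relation followed by an exchange of the summands defines a \emph{symmetric} relation.
We show that the resulting translation of tense formulas into $\logic{KB}$ preserves and reflects unifiability (Theorem~\ref{twist-theorem}).
Each of our main results is obtained through this translation.

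\subsubsection{Tense and description logics}

Unifiability without parameters is undecidable in every tense logic that is valid on the strict partial orders with no chain of four points (Theorem~\ref{tense-theorem}).
This covers $\Kt$, $\logic{K4}_t$, and the tense version of provability logic.
It follows that admissibility is undecidable in these logics, and that unification in $\mathcal{ALCI}$ is undecidable with one role and no role box.

The source of undecidability is a local-to-global principle (Theorem~\ref{patching}).
Following Wolter and Zakharyaschev's treatment of nominals, we let a distinguished point, a \emph{hub}, choose a substitution for its surroundings from a finite list.
Without nominals, there may be several nearby hubs whose choices conflict.
We therefore write the formula so that a hub can also satisfy it by exhibiting a nearby hub that disagrees with it about one extra variable.
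What we need is then a single formula that exposes all conflicts at once, however long the list of substitutions is.
A maximal independent set in the graph of conflicts provides one.

This step comes from distributed computing.
The greedy construction of a maximal independent set from a coloring is standard there (cf.\ Linial \cite{linial}), and its output is a \emph{weak coloring} in the sense of Naor and Stockmeyer \cite{naor-stockmeyer}.
Hella et al.\ \cite{hella} explain how modal formulas correspond to constant-time algorithms in anonymous networks.
Naor and Stockmeyer also prove that constant-time solvability of labeling problems is undecidable.
Their problems can inspect a neighborhood up to isomorphism, which modal formulas cannot do.

\subsubsection{Symmetric, epistemic, and intuitionistic logics}

With one parameter, unifiability is undecidable in
\begin{enumerate}[(a)]
\item every modal logic between $\logic{KB}$ and $\logic{KTB}$ (Theorem~\ref{symmetric-theorem}),
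\item the epistemic logic $\logic{S5}_n$ for every $n \geq 2$ (Theorem~\ref{epistemic-theorem}), and
\item bi-intuitionistic logic, the tense logic $\logic{S4}_t$, and the logic of Heyting algebras with an order-reversing involution (Theorem~\ref{intuitionistic-theorem}).
\end{enumerate}
The parameter cannot be removed from any of these statements (Remark~\ref{optimal}).

\subsection{Outline}

We fix terminology in \S\ref{sec:logics} and isolate the form that all our reductions take.
In \S\ref{sec:patching}, we prove the local-to-global principle and use it to encode a word problem in tense logic with several parameters.
The twist interpretation is the subject of \S\ref{sec:twist}, where we also bring the number of parameters down to one.
We draw the conclusions for classical modal logics in \S\ref{sec:undecidability} and for intuitionistic logics in \S\ref{sec:intuitionistic}.

\section{Logics and unifiers}
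\label{sec:logics}

\subsection{Formulas and structures}

We refer to Blackburn, de Rijke, and Venema \cite{brv} for basic modal logic.
A \emph{language} is given by finitely many diamonds and finitely many parameters.
Its formulas are built from these, from variables $p,q,\ldots$, and from $\bot$, $\lnot$, and $\land$.
The other connectives and the boxes are abbreviations.
A formula is \emph{ground} if it contains no variables.

A \emph{frame} is a set, which we allow to be empty, with a binary relation for each diamond.
A \emph{structure} is a frame together with a subset for each parameter, and a \emph{valuation} on it assigns a subset to each variable.
The truth of a ground formula at a point thus depends only on the structure.

\begin{notation}
  We write $\Tense$ for the class of frames $(W,R,R^{-1})$, and $\Dia$ and $\Past$ for the corresponding diamonds.
  In the language with one diamond, we write $\Sym$ for the class of symmetric frames and $\RSym$ for the class of reflexive symmetric frames.
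  An \emph{edge} of $(W,E) \in \RSym$ is a set $\{x,y\}$ with $x \mathrel{E} y$; in particular, every singleton is an edge.
\end{notation}

The logics $\Kt$, $\logic{KB}$, and $\logic{KTB}$ consist of the formulas valid on $\Tense$, $\Sym$, and $\RSym$ respectively.
A \emph{tense logic} is a normal extension of $\Kt$.
The logics $\logic{K4}_t$ and $\logic{S4}_t$ are those of the tense frames in which $R$ is transitive and a preorder respectively, and $\logic{S5}_n$ is the logic of frames with $n$ equivalence relations.
For the purposes of theoremhood, parameters behave like variables.

A \emph{substitution} replaces variables by formulas and leaves parameters alone.
A formula $\psi$ is \emph{$L$-unifiable} if $\sigma\psi \in L$ for some substitution $\sigma$, which may introduce arbitrary variables and parameters.
We call $\sigma$ \emph{ground} if its values are ground formulas of the language at hand.

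\subsection{Solutions and obstructions}

To treat many logics at once, we work with a strong form of unifiability and a strong form of its failure.

\begin{definition}
  Let $\psi$ be a formula.
  \begin{enumerate}[(a)]
  \item A \emph{solution} of $\psi$ over a class of frames $\cls{F}$ is a ground substitution $\sigma$ such that $\sigma\psi$ holds at every point of every structure on a frame in $\cls{F}$.
  \item An \emph{obstruction} to $\psi$ is a structure $M$ with a point $x$ at which $\psi$ is false under every valuation.
  \end{enumerate}
\end{definition}

By a theorem of Post \cite{post} and Markov, there is a finitely presented monoid whose word problem is undecidable.
We fix one, $S = \langle A \mid \cls{R} \rangle$, for the rest of the paper.
Words $u,v \in A^*$ are equal in $S$ when one can be turned into the other by finitely many replacements $wlw' \leftrightarrow wrw'$ with $(l,r) \in \cls{R}$.

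\begin{definition}
  \label{hard}
  A pair $(\cls{F},\cls{G})$ of classes of frames is \emph{hard with $k$ parameters} if, in a fixed language with $k$ parameters, one can compute from $u,v \in A^*$ a formula $\psi_{u,v}$ in two variables such that
  \begin{enumerate}[(a)]
  \item if $u = v$ in $S$, then $\psi_{u,v}$ has a solution over $\cls{F}$, and
  \item if $u \neq v$ in $S$, then $\psi_{u,v}$ has an obstruction on a frame in $\cls{G}$.
  \end{enumerate}
\end{definition}

\begin{proposition}
  \label{sandwich}
  Let $(\cls{F},\cls{G})$ be hard with $k$ parameters, and let $L$ be a logic that contains all formulas valid on $\cls{F}$ and is valid on $\cls{G}$.
  Then $L$-unifiability is undecidable for formulas with two variables and $k$ parameters.
\end{proposition}
\begin{proof}
  A solution over $\cls{F}$ is an $L$-unifier.
  Suppose instead that $(M,x)$ is an obstruction to $\psi$ on a frame in $\cls{G}$, and let $\sigma$ be any substitution.
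  Interpret all variables and any new parameters in $M$ arbitrarily.
  The sets defined by the formulas $\sigma(p)$ form a valuation, so $\sigma\psi$ is false at $x$ and does not belong to $L$.
  Hence $\psi_{u,v}$ is $L$-unifiable if and only if $u = v$ in $S$.
\end{proof}

\section{Patching substitutions}
\label{sec:patching}

Throughout this section, structures are based on tense frames and the language contains a parameter $h$.
We call the points that satisfy $h$ \emph{hubs}.

\begin{notation}
  The \emph{distance} between two points is measured in the undirected graph $R \cup R^{-1}$.
  We define
  \[
    \near{0}\varphi \defeq \varphi,
    \qquad\qquad
    \near{n+1}\varphi \defeq \near{n}\varphi \lor \Dia\near{n}\varphi \lor \Past\near{n}\varphi,
  \]
  so that $\near{n}\varphi$ holds at $x$ if and only if $\varphi$ holds within distance $n$ of $x$.
\end{notation}

\subsection{Breaking symmetry}

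A \emph{coloring} is a list of ground formulas $\kappa_1,\ldots,\kappa_m$ such that, in every structure, each hub satisfies exactly one of them and no other point satisfies any.
We first show that one bit suffices to witness a difference in color, for all hubs simultaneously.

\begin{lemma}
  \label{weak-coloring}
  For every coloring and every $n \geq 0$, there is a ground formula $\mu$ with the following property.
  In any structure, a hub $x$ that is within distance $n$ of a hub of another color is also within distance $n$ of a hub that disagrees with $x$ about $\mu$.
\end{lemma}
\begin{proof}
  Define by recursion on $i$
  \[
    \mu_i \defeq \kappa_i \land \lnot\near{n}\bigvee_{j<i}\mu_j,
    \qquad\qquad
    \mu \defeq \bigvee_{i \leq m}\mu_i.
  \]
  A hub of color $i$ satisfies $\mu$ if and only if it satisfies $\mu_i$.
  Let $x$ have color $i$, and let $y$ be a hub of color $j \neq i$ within distance $n$ of $x$.

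  If $\mu$ fails at $x$, then some $\mu_k$ with $k < i$ holds within distance $n$ of $x$, necessarily at a hub, and we are done.
  If $\mu$ holds at $x$, we claim that it fails at $y$.
  For $j < i$, this is part of the statement that $x$ satisfies $\mu_i$.
  For $j > i$, the point $y$ satisfies $\near{n}\mu_i$ because distance is symmetric, so it does not satisfy $\mu_j$.
\end{proof}

\subsection{From local to global solutions}

\begin{definition}
  \label{guarded-form}
  Let $\chi$ be a formula of modal depth at most $d$, and let $q$ be a variable that does not occur in $\chi$.
  We set
  \[
    \Split(\varphi) \defeq \near{2d}(h \land \varphi) \land \near{2d}(h \land \lnot\varphi),
    \qquad\qquad
    \widehat{\chi} \defeq (h \land \chi) \to \Split(q).
  \]
\end{definition}

In a structure with only one hub, $\Split(q)$ is always false and $\widehat{\chi}$ says that $\chi$ fails at the hub.
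In other structures, $\Split(q)$ gives us room to reconcile incompatible substitutions.

\begin{theorem}
  \label{patching}
  Suppose that every point of every structure satisfies $\tau\widehat{\chi}$ for some ground substitution $\tau$, which may depend on the structure and the point.
  Then $\widehat{\chi}$ has a solution over $\Tense$.
\end{theorem}
\begin{proof}
  By assumption, the set of all formulas $\lnot\tau\widehat{\chi}$ with $\tau$ ground is unsatisfiable.
  We apply first-order compactness to its standard translation.
  This gives ground substitutions $\tau_1,\ldots,\tau_N$ such that $\tau_1\widehat{\chi} \lor \cdots \lor \tau_N\widehat{\chi}$ holds at every point of every structure.

  Color each hub by the truth values of the $2N$ ground formulas $\tau_i\chi$ and $\tau_i(q)$.
  Let $\mu$ be the formula that Lemma~\ref{weak-coloring} provides for this coloring and $n = 2d$.
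  Write
  \[
    \iota_i \defeq h \land \lnot\tau_i\chi \land \bigwedge_{j<i}\tau_j\chi
  \]
  for the formula that picks out the hubs at which $\tau_i$ is the first substitution to falsify $\chi$.
  We define $\sigma$ by
  \[
    \sigma(q) \defeq \mu,
    \qquad\qquad
    \sigma(p) \defeq \bigvee_{i \leq N}\bigl(\near{d}\iota_i \land \tau_i(p)\bigr) \quad\text{for } p \neq q.
  \]
  The formula $\sigma\widehat{\chi}$ holds trivially at points that are not hubs, so let $x$ be a hub.
  If a hub of another color lies within distance $2d$ of $x$, then $\Split(\mu)$ holds at $x$ by Lemma~\ref{weak-coloring}, and hence so does $\sigma\widehat{\chi}$.

  Suppose now that all hubs within distance $2d$ of $x$ have the same color as $x$.
  They then agree about each $\tau_i(q)$, so each $\Split(\tau_i(q))$ is false at $x$.
  Since some $\tau_i\widehat{\chi}$ holds at $x$, some $\tau_i\chi$ is false at $x$.
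  Take the least such $i$.
  As the color of a hub determines which of the formulas $\iota_j$ it satisfies, every hub within distance $2d$ of $x$ satisfies $\iota_i$ and no other $\iota_j$.

  Let $y$ be any point within distance $d$ of $x$.
  Then $\near{d}\iota_i$ holds at $y$, as witnessed by $x$.
  For $j \neq i$, the formula $\near{d}\iota_j$ fails at $y$, since a witness would be a hub within distance $2d$ of $x$.
  Thus $\sigma(p)$ and $\tau_i(p)$ agree at $y$ for every variable $p$ of $\chi$.
  The truth of $\chi$ at $x$ depends only on the values of its variables within distance $d$ of $x$.
  It follows that $\sigma\chi$, like $\tau_i\chi$, is false at $x$, so again $\sigma\widehat{\chi}$ holds there.
\end{proof}

\subsection{Encoding the word problem}

Theorem~\ref{patching} lets us treat $\chi$ as an axiom scheme, all of whose ground instances are available at once.
We can therefore use the familiar encoding of a Thue system by modal axioms (cf.\ Kracht \cite{kracht:99}).
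We take parameters $h$, $t$, and $c_a$ for $a \in A$.

\begin{definition}
  For $a \in A$, set
  \[
    D_a\varphi \defeq \Dia\bigl(c_a \land \Dia(\Past h \land \varphi)\bigr).
  \]
  For a word $w = a_1 \cdots a_n$, set $D_w\varphi \defeq D_{a_1}\cdots D_{a_n}\varphi$.
  Given $u,v \in A^*$, define
  \[
    \chi_{u,v} \defeq \Box\bigwedge_{(l,r) \in \cls{R}}(D_l\,p \leftrightarrow D_r\,p) \;\land\; \Dia(D_u t \land \lnot D_v t).
  \]
  Let $\psi_{u,v} \defeq \widehat{\chi_{u,v}}$, where the number $d$ of Definition~\ref{guarded-form} is the larger of $2$ and the modal depth of $\chi_{u,v}$.
\end{definition}

\begin{lemma}
  \label{equal-words}
  If $u = v$ in $S$, then $\psi_{u,v}$ has a solution over $\Tense$.
\end{lemma}
\begin{proof}
  Fix a structure, and call a point \emph{bad} if it falsifies every ground instance of $\psi_{u,v}$.
  By Theorem~\ref{patching}, it is enough to show that there are no bad points.

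  A bad point $x$ is a hub that satisfies every ground instance of $\chi_{u,v}$ and falsifies $\Split(\alpha)$ for every ground $\alpha$.
  The last condition says that all hubs within distance $2d$ of $x$ satisfy the same ground formulas as $x$.
  Badness depends only on the ground formulas that a point satisfies, so these hubs are bad as well.

  Let $X$ be the set of $R$-successors of bad points.
  Suppose that $y \in X$, that $y \mathrel{R} y' \mathrel{R} z$, and that $z$ satisfies $\Past h$.
  A hub preceding $z$ is within distance $4 \leq 2d$ of a bad point preceding $y$.
  It is therefore bad, and $z \in X$.
  Consequently, if two ground formulas $\alpha$ and $\beta$ agree on $X$, then so do $D_a\alpha$ and $D_a\beta$ for every $a \in A$.

  Now let $(l,r) \in \cls{R}$ and $w,w' \in A^*$.
  The first conjunct of $\chi_{u,v}$, with $D_{w'}t$ in place of $p$, shows that $D_{lw'}t$ and $D_{rw'}t$ agree on $X$.
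  By the previous paragraph, so do $D_{wlw'}t$ and $D_{wrw'}t$.
  Since $u = v$ in $S$, it follows that $D_ut$ and $D_vt$ agree on $X$.
  But the second conjunct of $\chi_{u,v}$ gives every bad point a successor at which they disagree.
\end{proof}

\begin{lemma}
  \label{unequal-words}
  If $u \neq v$ in $S$, then $\psi_{u,v}$ has an obstruction on a tense frame.
\end{lemma}
\begin{proof}
  Take the set $\{*\} \sqcup S \sqcup (S \times A)$, and let $R$ consist of the pairs
  \[
    * \mathrel{R} s, \qquad s \mathrel{R} (s,a), \qquad (s,a) \mathrel{R} sa \qquad\qquad (s \in S,\ a \in A).
  \]
  Interpret $h$ by $\{*\}$, each $c_a$ by $S \times \{a\}$, and $t$ by the singleton containing the element of $S$ that $u$ represents.
  Under any valuation, $D_w\varphi$ holds at $s \in S$ if and only if $\varphi$ holds at $sw$.
  The first conjunct of $\chi_{u,v}$ holds at $*$ because $sl = sr$ for $(l,r) \in \cls{R}$, and the second is witnessed by the unit of $S$.
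  As $*$ is the only hub, $\Split(q)$ is false.
  Thus $\psi_{u,v}$ is false at $*$.
\end{proof}

\begin{corollary}
  \label{tense-hard}
  The pair $(\Tense,\Tense)$ is hard with $|A|+2$ parameters.
\end{corollary}

\section{The twist interpretation}
\label{sec:twist}

We now carry Corollary~\ref{tense-hard} over to a single symmetric relation.
Translations that reduce the number of modalities go back to Thomason \cite{thomason} and were studied systematically by Kracht and Wolter \cite{kracht-wolter}.
Ours has to meet an extra demand, since a solution must work in \emph{every} target structure, including those that were not built to encode anything.

\subsection{Interpretations}

\begin{definition}
  An \emph{interpretation} $I$ of a source language in a target language consists of a ground target formula $\delta$, a ground target formula $c^I$ for each source parameter $c$, and, for each source diamond $\Dia$, an operator of the form
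  \[
    \Dia^I\varphi = \Dia_{i_1}(\alpha_1 \land \Dia_{i_2}(\alpha_2 \land \cdots \Dia_{i_k}(\delta \land \varphi)\cdots)),
  \]
  where the $\Dia_{i_j}$ are target diamonds and the $\alpha_j$ are ground target formulas.
  We omit $\alpha_j$ when it is $\top$.
  The translation $\psi^I$ of a source formula $\psi$ replaces each $c$ by $c^I$ and each $\Dia$ by $\Dia^I$.
  We write $I(\psi) \defeq \delta \to \psi^I$.
\end{definition}

A target structure $N$ induces a source structure $N^I$.
Its points are the points of $N$ that satisfy $\delta$, and $c$ holds at those that satisfy $c^I$.
The relation for $\Dia$ links $x$ to $y$ when $N$ contains a path from $x$ to $y$ of the shape that $\Dia^I$ describes.
By induction on $\psi$, for every valuation $V$ on $N$ and every point $x$ of $N^I$,
\begin{equation}
  \label{truth}
  N,V,x \models \psi^I
  \quad\text{if and only if}\quad
  N^I,V{\restriction}N^I,x \models \psi.
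\end{equation}

\begin{proposition}
  \label{transfer}
  Let $I$ be an interpretation and $\psi$ a source formula.
  \begin{enumerate}[(a)]
  \item Suppose that the frame of $N^I$ is in $\cls{F}$ whenever that of $N$ is in $\cls{F}'$.
    If $\psi$ has a solution over $\cls{F}$, then $I(\psi)$ has a solution over $\cls{F}'$.
  \item Suppose that every structure on a frame in $\cls{G}$ is isomorphic to $N^I$ for some $N$ on a frame in $\cls{G}'$.
    If $\psi$ has an obstruction on a frame in $\cls{G}$, then $I(\psi)$ has one on a frame in $\cls{G}'$.
  \end{enumerate}
  If both suppositions hold and $(\cls{F},\cls{G})$ is hard in the source language, then $(\cls{F}',\cls{G}')$ is hard in the target language.
\end{proposition}
\begin{proof}
  Given a solution $\sigma$ of $\psi$, the ground substitution $p \mapsto \sigma(p)^I$ sends $I(\psi)$ to $\delta \to (\sigma\psi)^I$, which holds everywhere by \eqref{truth}.
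  If $(N^I,x)$ is an obstruction to $\psi$, then $(N,x)$ is an obstruction to $I(\psi)$, again by \eqref{truth}.
  Finally, $\psi \mapsto I(\psi)$ is computable and introduces no variables.
\end{proof}

\subsection{Twisting a frame}

Let $(W,R,R^{-1})$ be a tense frame.
On $W \times \{+,-\}$, put $R$ on the first copy of $W$ and $R^{-1}$ on the second.
Exchanging the copies turns this relation into its converse, so the composite of the relation with the exchange is symmetric: it links $(x,+)$ with $(y,-)$ exactly when $x \mathrel{R} y$.
On the algebra of subsets, which is the product of the tense algebra $\mathcal{P}(W)$ with its dual, the new diamond is
\[
  (X,Y) \longmapsto (\Dia Y, \Past X).
\]
To recover $R$ we also need the exchange itself.
We record it in the same graph by joining $(x,+)$ to $(x,-)$ through a midpoint $(x,0)$.

\begin{definition}
  Let $M$ be a structure on $(W,R,R^{-1})$.
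  Its \emph{twist} $\Tw(M)$ is the structure on $W \times \{0,+,-\}$ whose relation $E$ is the least reflexive symmetric relation with
  \[
    (x,0) \mathrel{E} (x,+), \qquad (x,0) \mathrel{E} (x,-), \qquad (x,+) \mathrel{E} (y,-) \text{ whenever } x \mathrel{R} y.
  \]
  A parameter of $M$ holds at $(x,i)$ when it holds at $x$.
  Three new parameters $s_0$, $s_+$, and $s_-$ hold on the three copies of $W$ respectively.
\end{definition}

We define an interpretation $\T$ of the tense language in the language of $\Tw(M)$ as follows.

\begin{component}[$\T$, points and parameters]
  We take $\delta \defeq s_0$ and interpret each parameter by itself.
\end{component}

\begin{component}[$\T$, modalities]
  The two diamonds visit the signed copies in opposite orders:
  \begin{align*}
    \Dia^\T\varphi &\defeq \Dia(s_+ \land \Dia(s_- \land \Dia(s_0 \land \varphi))), \\
    (\Past)^\T\varphi &\defeq \Dia(s_- \land \Dia(s_+ \land \Dia(s_0 \land \varphi))).
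  \end{align*}
\end{component}

\begin{lemma}
  \label{twist-frames}
  If $N$ is any structure on a symmetric frame, then $N^\T$ is based on a tense frame.
  Moreover, $\Tw(M)^\T \cong M$ for every structure $M$ on a tense frame.
\end{lemma}
\begin{proof}
  In a symmetric frame, a path between points of $N^\T$ has the shape described by $\Dia^\T$ if and only if its reverse has the shape described by $(\Past)^\T$.
  The two induced relations are therefore converse to each other.
  In $\Tw(M)$, the paths of the first shape are $(x,0),(x,+),(y,-),(y,0)$ with $x \mathrel{R} y$, so $(x,0) \mapsto x$ is an isomorphism.
\end{proof}

In the opposite direction, a ground formula $\alpha$ about $\Tw(M)$ amounts to three ground tense formulas $\alpha^0$, $\alpha^+$, and $\alpha^-$ about $M$.
These translations commute with the Boolean connectives and fix the old parameters.
We let $s_j^i$ be $\top$ if $i = j$ and $\bot$ otherwise, and we set
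\[
  (\Dia\alpha)^0 \defeq \alpha^0 \lor \alpha^+ \lor \alpha^-,
  \quad
  (\Dia\alpha)^+ \defeq \alpha^+ \lor \alpha^0 \lor \Dia\alpha^-,
  \quad
  (\Dia\alpha)^- \defeq \alpha^- \lor \alpha^0 \lor \Past\alpha^+.
\]
By induction, $\alpha$ holds at $(x,i)$ in $\Tw(M)$ if and only if $\alpha^i$ holds at $x$ in $M$.
Having translations in both directions, we obtain the following.

\begin{theorem}
  \label{twist-theorem}
  Let $\logic{KB} \subseteq L \subseteq \logic{KTB}$.
  A tense formula $\psi$ is $\Kt$-unifiable if and only if $\T(\psi)$ is $L$-unifiable.
  Furthermore, the pair $(\Sym,\RSym)$ is hard with $|A|+5$ parameters.
\end{theorem}
\begin{proof}
  Any unifier can be made ground by replacing the variables and new parameters in its values with $\bot$.
  A ground $\Kt$-unifier of $\psi$ is a solution over $\Tense$.
  By Lemma~\ref{twist-frames} and Proposition~\ref{transfer}(a), it gives a solution of $\T(\psi)$ over $\Sym$, which is an $L$-unifier.

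  Conversely, let $\tau$ be a ground $L$-unifier of $\T(\psi)$, and let $x$ be a point of a structure $M$ on a tense frame.
  The frame of $\Tw(M)$ validates $L$, so $\tau(\psi^\T)$ holds at $(x,0)$.
  By \eqref{truth} and Lemma~\ref{twist-frames}, $\psi$ holds at $x$ when each $p$ is interpreted by the set that $\tau(p)^0$ defines.
  Hence $p \mapsto \tau(p)^0$ is a $\Kt$-unifier of $\psi$.

  The last claim follows from Corollary~\ref{tense-hard}, Lemma~\ref{twist-frames}, and Proposition~\ref{transfer}.
\end{proof}

\subsection{Reducing to one parameter}

We use the notation $\near{n}$ for symmetric frames too, reading $\Past$ as $\Dia$.

\begin{proposition}
  \label{one-parameter}
  The pair $(\Sym,\RSym)$ is hard with one parameter.
\end{proposition}
\begin{proof}
  Enumerate the sets of parameters of the language of Theorem~\ref{twist-theorem} as $P_1,\ldots,P_m$.
  We interpret that language in the language with a single parameter $c$.
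  For $\ell \geq 1$, let
  \[
    \lambda_\ell \defeq \near{\ell}\lnot\near{\ell-1}\lnot c.
  \]
  We set $\delta \defeq \lnot c$ and $\Dia^I\varphi \defeq \Dia(\delta \land \varphi)$.
  For a source parameter $b$, we let $b^I$ be the disjunction of the formulas $\lambda_\ell \land \lnot\lambda_{\ell+1}$ over those $\ell$ with $b \in P_\ell$.
  If $N$ is symmetric, then so is $N^I$.

  Let $M$ be a source structure on a frame in $\RSym$, and write $P_{\ell(x)}$ for the set of parameters true at $x$.
  Form $N$ by attaching to each point $x$ a path of $\ell(x)$ new points, with loops, and by making $c$ true exactly at the new points.
  Consider the $j$th point of the path attached to $y$, counting $y$ itself as the $0$th.
  Its distance from the set of old points is $j$, and its distance from an old point $x$ is $\operatorname{dist}(x,y) + j$.
  It therefore witnesses $\lambda_\ell$ at $x$ if and only if $j \geq \ell$ and $\operatorname{dist}(x,y) + j \leq \ell$, that is, if and only if $y = x$ and $j = \ell$.
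  Thus $\lambda_\ell$ holds at $x$ exactly when $\ell \leq \ell(x)$, and $N^I \cong M$.
  We conclude by Proposition~\ref{transfer}.
\end{proof}

\section{Undecidability}
\label{sec:undecidability}

All undecidability statements from here on concern formulas in two variables.

\begin{theorem}
  \label{symmetric-theorem}
  If $\logic{KB} \subseteq L \subseteq \logic{KTB}$, then $L$-unifiability with one parameter is undecidable.
\end{theorem}
\begin{proof}
  Combine Propositions~\ref{sandwich} and~\ref{one-parameter}.
\end{proof}

A graph with one distinguished subset is easy to represent in other kinds of frames, and our remaining results all start from Proposition~\ref{one-parameter}.
We write a structure on a frame in $\RSym$ as $(W,E,C)$, where $C \subseteq W$ interprets the parameter $c$.

\begin{theorem}
  \label{tense-theorem}
  Let $L$ be a tense logic that is valid on all strict partial orders with no chain of four points.
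  Then $L$-unifiability without parameters is undecidable, and so is the admissibility of rules in $L$.
\end{theorem}
\begin{proof}
  We interpret the language of Proposition~\ref{one-parameter} in the tense language without parameters by
  \[
    \delta \defeq \Dia\top \land \Box\Box\bot,
    \qquad
    c^I \defeq \Past\top,
    \qquad
    \Dia^I\varphi \defeq \Dia\Past(\delta \land \varphi).
  \]
  In any tense frame, the induced relation is that of having a common successor, which is symmetric.

  Given $(W,E,C)$, let $N$ be the disjoint union of $W$, the set of edges, and one further point $o$.
  Order $N$ by the transitive closure of the pairs $x < e$ for $x \in e$ and $o < x$ for $x \in C$.
  This is a strict partial order with no chain of four points.
  Every $x \in W$ satisfies $\delta$, as it lies below the edge $\{x\}$ and only below edges.
  Edges have no successors.
  The point $o$ has no successor if $C$ is empty, and otherwise it begins a chain of three points.
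  Hence $\delta$ defines $W$.
  Two points of $W$ have a common successor if and only if they are related by $E$, and a point of $W$ has a predecessor if and only if it is in $C$.
  Thus $N^I \cong (W,E,C)$, and Propositions~\ref{transfer} and~\ref{sandwich} give the first claim.

  For the second, $L$ is consistent, so $\psi/\bot$ is admissible if and only if $\psi$ is not $L$-unifiable.
\end{proof}

In description logic, two concepts are \emph{unifiable} if they become equivalent after concepts are substituted for designated concept variables \cite{baader-narendran}.

\begin{corollary}
  Unifiability of $\mathcal{ALCI}$ concepts is undecidable, even for concepts with one role and no concept constants.
\end{corollary}
\begin{proof}
  Read $\Dia$ and $\Past$ as $\exists r$ and $\exists r^{-}$, and ask whether the concept $\psi$ is unifiable with $\top$.
  It makes no difference whether substitutions may use further roles: in an obstruction, we can interpret these arbitrarily.
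\end{proof}

\begin{theorem}
  \label{epistemic-theorem}
  For $n \geq 2$, $\logic{S5}_n$-unifiability with one parameter is undecidable.
\end{theorem}
\begin{proof}
  We use the interpretation
  \[
    \delta \defeq c \land \Box_2 c,
    \qquad
    c^I \defeq \Dia_1(c \land \Dia_2\lnot c),
    \qquad
    \Dia^I\varphi \defeq \Dia_1\Dia_2\Dia_1(\delta \land \varphi).
  \]
  The induced relation is symmetric whenever the relations $R_1$ and $R_2$ are.

  Given $(W,E,C)$, let $N$ consist of the points $x \in W$, the pairs $(x,e)$ where $e$ is an edge containing $x$, and two points $m_x$ and $m'_x$ for each $x \in C$.
  The $R_1$-class of $x \in W$ consists of $x$, the pairs $(x,e)$, and $m_x$ if it exists; each $m'_x$ is alone in its $R_1$-class.
  The $R_2$-classes are the sets $\{x\}$ for $x \in W$, the sets $\{(x,e) \mid x \in e\}$ for edges $e$, and the sets $\{m_x,m'_x\}$.
  Any further relations are the identity.
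  The parameter $c$ holds at the points of $W$ and at the points $m_x$.

  Then $\delta$ defines $W$, and $c \land \Dia_2\lnot c$ holds exactly at the points $m_x$.
  The $R_1$-classes of distinct $x,y \in W$ meet a common $R_2$-class if and only if $\{x,y\}$ is an edge.
  Thus $N^I \cong (W,E,C)$, and we conclude by Propositions~\ref{transfer} and~\ref{sandwich}.
\end{proof}

\section{Reversing the order in intuitionistic logic}
\label{sec:intuitionistic}

Rauszer's \emph{bi-intuitionistic logic} $\logic{BiInt}$ \cite{rauszer} extends intuitionistic logic by a connective $\alpha - \beta$ dual to implication.
It is the logic of \emph{bi-Heyting algebras}, the lattices $H$ for which both $H$ and $H^{\mathrm{op}}$ are Heyting algebras.
In its Kripke semantics, formulas denote upward closed subsets of a poset, and $x$ forces $\alpha - \beta$ when some $y \leq x$ forces $\alpha$ but not $\beta$.
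We use two standard facts, for which see Wolter \cite{wolter}.
First, $\logic{BiInt}$ is sound for all posets and complete for finite ones.
Second, its theorems are sent to theorems of $\logic{S4}_t$ by the G\"odel translation $G$, which commutes with $\bot$, $\top$, $\land$, and $\lor$, prefixes $\Box$ to atoms, and satisfies
\[
  G(\alpha \to \beta) = \Box(G\alpha \to G\beta),
  \qquad\qquad
  G(\alpha - \beta) = \Past(G\alpha \land \lnot G\beta).
\]

A \emph{symmetric Heyting algebra} \cite{monteiro} is a Heyting algebra with an order-reversing involution $\rev$.
We write $\logic{SymInt}$ for the set of formulas that evaluate to $1$ in all such algebras.

\begin{definition}
  For a modal formula $\varphi$ with one diamond, we define a bi-intuitionistic formula $\varphi^*$.
  The translation fixes atoms, reads $\bot$, $\lnot$, and $\land$ intuitionistically, and satisfies $(\Dia\varphi)^* \defeq \top - \lnot\varphi^*$.
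\end{definition}

For a poset $P$, let $\operatorname{Max}P \in \RSym$ be the frame of its maximal points, two of which are related when they have a common lower bound.

\begin{lemma}
  \label{maximal}
  Suppose that every point of $P$ lies below a maximal point, and interpret the atoms by upward closed sets.
  A maximal point forces $\varphi^*$ if and only if it satisfies $\varphi$ in $\operatorname{Max}P$ under the restricted interpretation.
\end{lemma}
\begin{proof}
  We argue by induction on $\varphi$.
  The intuitionistic connectives behave classically at maximal points.
  A point $x$ forces $\top - \lnot\varphi^*$ if and only if there are $y \leq x$ and $z \geq y$ such that $z$ forces $\varphi^*$.
  As forcing is upward closed, we may take $z$ to be maximal.
\end{proof}

\begin{theorem}
  \label{intuitionistic-theorem}
  Unifiability with one parameter is undecidable in $\logic{BiInt}$, in $\logic{S4}_t$, and in $\logic{SymInt}$.
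\end{theorem}
\begin{proof}
  Let $\psi$ be the formula that Proposition~\ref{one-parameter} associates with $u,v \in A^*$, and set $\alpha \defeq \lnot\lnot\psi^*$.

  Suppose that $u = v$ in $S$, and let $\sigma$ be a solution of $\psi$ over $\Sym$.
  The substitution $\rho(p) \defeq \sigma(p)^*$ sends $\alpha$ to $\lnot\lnot(\sigma\psi)^*$.
  By Lemma~\ref{maximal}, $(\sigma\psi)^*$ is forced at all maximal points of a finite poset, so $\rho\alpha$ is forced at all points.
  Thus $\rho$ unifies $\alpha$ in $\logic{BiInt}$.

  Suppose that $u \neq v$ in $S$, and let $((W,E,C),x)$ be an obstruction to $\psi$ with $(W,E) \in \RSym$.
  Let $P$ be the disjoint union of $W$ and the set of edges, with each edge placed below its members.
  Then $\operatorname{Max}P \cong (W,E)$ and $C$ is upward closed.
  By Lemma~\ref{maximal},
  \begin{equation}
    \label{refutation}
    \text{if $c$ denotes $C$, then $x$ does not force $\alpha$, whatever the variables denote.}
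  \end{equation}
  Hence $\alpha$ has no unifier.
  This proves the claim for $\logic{BiInt}$.

  For $\logic{S4}_t$, we use the formula $G\alpha$.
  Every formula $G\beta$ is equivalent to $\Box G\beta$ in $\logic{S4}_t$.
  In the first case above, the substitution $p \mapsto G(\rho(p))$ therefore sends $G\alpha$ to a formula equivalent to the theorem $G(\rho\alpha)$.
  In the second case, regard $P$ as a tense frame.
  The formula $G\alpha$ holds at $x$ under a valuation if and only if $x$ forces $\alpha$ when each $p$ denotes the set defined by $\Box p$.
  So \eqref{refutation} provides an obstruction to $G\alpha$.

  For $\logic{SymInt}$, we regard $\beta - \gamma$ as an abbreviation of $\rev(\rev\gamma \to \rev\beta)$.
  Since $\rev$ reverses the order, this operation makes every symmetric Heyting algebra into a bi-Heyting algebra.
  In the first case, $\rho$ is therefore still a unifier of $\alpha$.
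  In the second case, we twist once more.
  Let $H$ be the bi-Heyting algebra of upward closed subsets of $P$.
  Then $H \times H^{\mathrm{op}}$ is a symmetric Heyting algebra with $\rev(a,b) \defeq (b,a)$.
  Its bi-Heyting operations are determined by its order, so they are computed componentwise and preserved by the projection to $H$.
  Interpret $c$ by $(C,C)$.
  By \eqref{refutation}, no assignment of the variables gives $\alpha$ the value $1$, so no substitution instance of $\alpha$ belongs to $\logic{SymInt}$.
\end{proof}

\begin{remark}
  \label{optimal}
  In the logics of Theorems~\ref{epistemic-theorem} and~\ref{intuitionistic-theorem}, every formula without variables or parameters is equivalent to $\top$ or $\bot$.
  In those of Theorem~\ref{symmetric-theorem}, it is equivalent to a Boolean combination of $\Dia\top$.
  Unifiability without parameters can therefore be decided in all of these logics by trying finitely many substitutions, and one parameter is the least number for which the theorems hold.
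\end{remark}

Unifiability with parameters is decidable in intuitionistic logic \cite{rybakov:92} and in $\logic{K4}$ and $\logic{S4}$ \cite{rybakov:97,jerabek}, so in Theorems~\ref{tense-theorem} and~\ref{intuitionistic-theorem} it is the ability to look backwards that causes undecidability.
Our argument depends on that ability in two ways: a point reads off its substitution from a hub that precedes it, and two hubs in conflict must be able to see each other.
The twist changes how the converse relation is presented but does not remove it.
For this reason, our method says nothing about unification in the basic modal logic $\logic{K}$.

\begin{thebibliography}{99}

\bibitem{baader-ghilardi}
F.~Baader and S.~Ghilardi.
Unification in modal and description logics.
\emph{Logic Journal of the IGPL}, 19(6), 2011.

\bibitem{baader-narendran}
F.~Baader and P.~Narendran.
Unification of concept terms in description logics.
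\emph{Journal of Symbolic Computation}, 31(3), 2001.

\bibitem{balbiani-gencer}
P.~Balbiani and \c{C}.~Gencer.
About the unification type of modal logics between KB and KTB.
\emph{Studia Logica}, 108, 2020.

\bibitem{brv}
P.~Blackburn, M.~de Rijke, and Y.~Venema.
\emph{Modal Logic}.
Cambridge University Press, 2001.

\bibitem{cavallo-sattler}
E.~Cavallo and C.~Sattler.
Eliminating reversals from cubical type theories.
In \emph{41st Annual Symposium on Logic in Computer Science (LICS 2026)}, LIPIcs 380, article 82, 2026.
arXiv:2605.15080.

\bibitem{ghilardi:99}
S.~Ghilardi.
Unification in intuitionistic logic.
\emph{Journal of Symbolic Logic}, 64(2), 1999.

\bibitem{ghilardi:00}
S.~Ghilardi.
Best solving modal equations.
\emph{Annals of Pure and Applied Logic}, 102(3), 2000.

\bibitem{hella}
L.~Hella, M.~J\"arvisalo, A.~Kuusisto, J.~Laurinharju, T.~Lempi\"ainen, K.~Luosto, J.~Suomela, and J.~Virtema.
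Weak models of distributed computing, with connections to modal logic.
\emph{Distributed Computing}, 28(1), 2015.

\bibitem{jerabek}
E.~Je\v{r}\'abek.
Rules with parameters in modal logic I.
\emph{Annals of Pure and Applied Logic}, 166(9), 2015.

\bibitem{kracht:98}
M.~Kracht.
On extensions of intermediate logics by strong negation.
\emph{Journal of Philosophical Logic}, 27(1), 1998.

\bibitem{kracht:99}
M.~Kracht.
\emph{Tools and Techniques in Modal Logic}.
Elsevier, 1999.

\bibitem{kracht-wolter}
M.~Kracht and F.~Wolter.
Normal monomodal logics can simulate all others.
\emph{Journal of Symbolic Logic}, 64(1), 1999.

\bibitem{linial}
N.~Linial.
Locality in distributed graph algorithms.
\emph{SIAM Journal on Computing}, 21(1), 1992.

\bibitem{monteiro}
A.~Monteiro.
Sur les alg\`ebres de Heyting sym\'etriques.
\emph{Portugaliae Mathematica}, 39, 1980.

\bibitem{naor-stockmeyer}
M.~Naor and L.~Stockmeyer.
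What can be computed locally?
\emph{SIAM Journal on Computing}, 24(6), 1995.

\bibitem{post}
E.~L. Post.
Recursive unsolvability of a problem of Thue.
\emph{Journal of Symbolic Logic}, 12(1), 1947.

\bibitem{rauszer}
C.~Rauszer.
Semi-Boolean algebras and their applications to intuitionistic logic with dual operations.
\emph{Fundamenta Mathematicae}, 83, 1974.

\bibitem{rybakov:92}
V.~V. Rybakov.
Rules of inference with parameters for intuitionistic logic.
\emph{Journal of Symbolic Logic}, 57(3), 1992.

\bibitem{rybakov:97}
V.~V. Rybakov.
\emph{Admissibility of Logical Inference Rules}.
Elsevier, 1997.

\bibitem{thomason}
S.~K. Thomason.
Reduction of tense logic to modal logic I.
\emph{Journal of Symbolic Logic}, 39(3), 1974.

\bibitem{wolter}
F.~Wolter.
On logics with coimplication.
\emph{Journal of Philosophical Logic}, 27(4), 1998.

\bibitem{wolter-zakharyaschev}
F.~Wolter and M.~Zakharyaschev.
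Undecidability of the unification and admissibility problems for modal and description logics.
\emph{ACM Transactions on Computational Logic}, 9(4), 2008.

\end{thebibliography}

\end{document}
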